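# The Boltzmann–Grad limit for hard-sphere mixtures on the whole regular lifespan, with an almost optimal rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the Boltzmann system for any finite mixture of hard spheres in $\mathbb R^d$, $d\ge2$, with arbitrary mass and radius ratios. The derivation holds on every finite time interval on which the kinetic solution has a Gaussian bound, for both canonical and grand-canonical data. For Lipschitz data the $L^1$ error is $\varepsilon^{1-o(1)}$, and the exponent $1$ cannot be improved.

## 1. Setting and results

### 1.1 The model

Fix $d\ge2$ and finitely many species $\alpha$, with masses $m_\alpha>0$ and radii $\varepsilon r_\alpha>0$. A state is $z=(x,v,\alpha)$, and $dz$ includes the sum over $\alpha$. Put
$$\mu=\varepsilon^{1-d},\qquad \sigma=\sigma_{\alpha\alpha_*}=r_\alpha+r_{\alpha_*},\qquad \Gamma_\beta(z)=e^{-\beta m_\alpha|v|^2}.$$
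Two particles *overlap* if their centres are at distance less than $\varepsilon\sigma$. Particles move freely and collide elastically. With unit normal $\omega$ and $b=\omega\cdot(v_*-v)$, the scattering rule is
$$v'=v+\frac{2m_{\alpha_*}}{m_\alpha+m_{\alpha_*}}\,b\,\omega,\qquad v_*'=v_*-\frac{2m_\alpha}{m_\alpha+m_{\alpha_*}}\,b\,\omega. \tag{1.1}$$
The Boltzmann system is
$$(\partial_t+v\cdot\nabla_x)f=\sum_{\alpha_*}\sigma^{d-1}\!\iint b_+\big[f(x,v',\alpha)f(x,v_*',\alpha_*)-f(x,v,\alpha)f(x,v_*,\alpha_*)\big]d\omega\,dv_*. \tag{1.2}$$

The correlation functions $F_s$ of the gas are defined by $F_0=1$ and
$$\mu^s\int\varphi F_s(t)=\mathbb E\sum_{i_1,\dots,i_s\text{ distinct}}\varphi(z_{i_1}(t),\dots,z_{i_s}(t)).$$
Let $f_0$ be a probability density giving mass $c_\alpha>0$ to species $\alpha$. We consider two initial laws, each conditioned on the absence of overlaps.

* **Grand canonical:** a Poisson process of intensity $\mu f_0$.
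* **Canonical:** for each $\alpha$, a fixed number $N_\alpha=\mu c_\alpha+O(1)$ of independent particles with density $f_0(\cdot,\cdot,\alpha)/c_\alpha$.

The conditioned data of [2] are the canonical case with two species. There $F_s$ is the mixed marginal multiplied by $\mu^{-s}\prod_\alpha N_\alpha!/(N_\alpha-s_\alpha)!$.

### 1.2 Previous results

Ampatzoglou, Miller and Pavlović [2] extended Lanford's theorem [10] to binary mixtures. They prove convergence of observables on a short time interval. For conditioned $\vartheta$-Hölder data they state the rate $\varepsilon^\gamma$ for every $\gamma<\vartheta$.

For one species, Deng, Hani and Ma [5] removed the short-time restriction. For grand-canonical Lipschitz data they obtain an $L^1$ error $\varepsilon^\theta$, for some $\theta(d)>0$ and all $s\le|\log\varepsilon|$. Later work treats the torus [6, 9], short-range potentials [7, 11] and fluctuations [12]. To my knowledge, all these long-time results concern identical particles.

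It is remarked in [5] that a refined proof should give the exponent $1-$ for $s=1$, and that the canonical ensemble would need a much longer proof. Neither is carried out there.

### 1.3 The new result

**Theorem.** *Let $f\ge0$ be a continuous mild solution of (1.2) on $[0,T]$ with initial value $f_0$. Suppose that for some $A,\beta>0$ and $\vartheta\in(0,1]$,*
$$f(t)\le A\Gamma_{2\beta}\qquad(0\le t\le T), \tag{A1}$$
$$f_0\le AW\Gamma_{2\beta},\qquad |f_0(x+y,v,\alpha)-f_0(x,v,\alpha)|\le A|y|^\vartheta W(x)\Gamma_{2\beta}\quad(|y|\le1). \tag{A2}$$
*Here $W(x)>0$ is bounded and integrable, with $W(x+y)\le(1+|y|)^{d+1}W(x)$. Start the gas from either initial law. Then for every $\gamma<\vartheta$, every $B\ge1$ and all small $\varepsilon$,*
$$\sup_{0\le t\le T}\big\|F_s(t)-f(t)^{\otimes s}\big\|_{L^1}\le\varepsilon^\gamma\qquad\text{for }1\le s\le|\log\varepsilon|^B.$$

There is no smallness condition on $A$ or $T$. The theorem is new in three respects.

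1. It derives the mixture system on the whole regular lifespan.
2. It covers the canonical ensemble on that lifespan.
3. It gives the rate $\varepsilon^{1-o(1)}$ when $\vartheta=1$. The grand-canonical error is at least $c\varepsilon$ already at $t=0$ (Section 6).

Points 2 and 3 improve [5] even for one species. Indeed, the hypotheses of [5] imply (A2) with $\vartheta=1$ and $W(x)=\sum_{k\in\mathbb Z^d}a_k(1+|x-k|)^{-d-1}$, where the $a_k$ are the local suprema assumed summable there.

Our convergence is in $L^1$, whereas that of [2] is locally uniform in $x$ and weak in $v$. We treat chaotic data, not the general hierarchy data allowed in [2] for short times.

**Method and credit.** We use the correlation errors of Pulvirenti and Simonella [13] and the strategy of [5]: cut time into layers, and expand only the correlated part into earlier layers. We do not use the molecules, cutting algorithm or truncated dynamics of [5]. They are replaced by a pathwise truncation of the BBGKY series (Lemma 2) and a probabilistic recollision bound (Proposition 4).

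An energy budget giving the small parameter $T/\sqrt L$, and an exposure argument related to Lemma 6, appear in [11]. Lemma 7 is a virial estimate in the spirit of [8, 14]. The integration over relative translations in Lemma 8 is a device from [3].

**Conventions.** Fix $t\le T$ and a large integer $L$. Put $t_j=jt/L$, and call $[t_j,t_{j+1}]$ *layer $j$*. Let $\ell=|\log\varepsilon|$.

Constants $C_0$ depend only on $d,A,\beta,T$, the masses and the radii. In particular they do not depend on $L$. Constants $C,c>0$ may depend on all fixed parameters, but not on $\varepsilon$ or $t$. The symbol $\Lambda$ denotes a quantity $\ell^{C}$. All of these may change from line to line.

The only property of the initial law that we use, besides absolute continuity, is the following. For some $c_0>0$, all $1\le h\le\varepsilon^{-c_0}$ and all non-overlapping $Z=(z_1,\dots,z_h)$,
$$\Big|\sum_{I\subset[h]}(-1)^{h-|I|}F_{|I|}(0,Z_I)\prod_{i\notin I}f_0(z_i)\Big|\le C^h\varepsilon^{\max(1,c_0h)}(W\Gamma_\beta)^{\otimes h}(Z). \tag{I}$$
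This is proved in Section 6. It implies $\|F_h\|_1\le C^h$. Hence the particle number $N$ satisfies $\mathbb E(1+N)^h\le(C\mu)^h$ for $h\le\Lambda$.

## 2. Pseudo-trajectories

The hard-sphere flow is defined almost everywhere and preserves Lebesgue measure [1, 2]. We also use the theorem of Burago, Ferleger and Kononenko [4]: $k$ hard balls in $\mathbb R^d$ undergo at most
$$\Big(32\sqrt{m_{\max}/m_{\min}}\;(r_{\max}/r_{\min})\,k^{3/2}\Big)^{k^2}$$
collisions.

A *pseudo-trajectory* in layer $j$ starts from $s$ particles at time $t_{j+1}$ and runs backward. The particles in a set $I\subset[s]$ are *real*, and the others are *ghosts*. Real particles collide with each other. Ghosts pass through everything.

At times $u_1>\dots>u_n$ in the layer, particles $s+1,\dots,s+n$ are *created*. For each creation we choose a parent $p$ among the particles present, a species, a velocity $v$ and a unit vector $\omega$. The child is placed at $x_p+\varepsilon\sigma\omega$ and inherits the real or ghost status of $p$. Put $b=\omega\cdot(v-v_p)$.

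* If $b>0$, the creation is a *gain*, and both velocities are scattered by (1.1).
* If $b<0$, it is a *loss*, and the velocities are unchanged.

In both cases parent and child then move apart for as long as both move straight. The pseudo-trajectory is *valid* if real particles never overlap. Define
$$(Q^I_{s,n}G)(Z_s)=\sum_{\text{parents, species}}\int \mathbf 1_{\rm valid}\prod_{i=1}^n(\sigma_i^{d-1}b_i)\;G(Z_{s+n}(t_j))\,du\,d\omega\,dv .$$
Write $Q=Q^{[s]}$. The operator $|Q^I|$ has $|b_i|$ in place of $b_i$.

We use the standard flux change of variables. For a function $\Psi\geq0$ of the pseudo-trajectory,
$$\int dZ_s\sum\int\mathbf 1_{\rm valid}\prod_i(\sigma_i^{d-1}|b_i|)\,\Psi\,du\,d\omega\,dv=\mu^n\int dY\sum_{\substack{\text{valid pseudo-trajectories}\\ \text{ending at }Y}}\Psi. \tag{2.1}$$
It follows one creation at a time. The flow between creations preserves Lebesgue measure, the flux through the contact surface is $(\varepsilon\sigma)^{d-1}|b|\,du\,d\omega\,dv$, and scattering preserves this flux.

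The formula iterates over several layers, with particles dropped at prescribed times. In that case $Y$ lists the last state of each particle. It also shows that grazing or multiple collisions occur only on null sets, which we ignore.

Read forward in time, an all-real pseudo-trajectory is a *history*. This is a hard-sphere evolution in which, at some collisions, one partner is removed. The other partner either scatters (sign $+$) or keeps its velocity (sign $-$).

By [4], at most $e^{Ck^4}$ histories start from a given configuration of $k$ particles. Therefore (2.1) gives
$$\big\||Q|_{s,n}\big\|_{L^1\to L^1}\le\mu^ne^{C(s+n)^4}. \tag{2.2}$$

To bound the factors $b$ we use $|b|\le(1+|v|)(1+|v_p|)$ and two elementary inequalities. If $k\ge i$ particles satisfy $\sum m_p|v_p|^2\le\mathcal E$, then
$$\frac1k\sum_p(1+|v_p|)^2\le C_0\Big(1+\frac{\mathcal E}{i}\Big),\qquad \prod_{i=1}^n\Big(1+\frac{\mathcal E}i\Big)\le\frac{(n+\mathcal E)^n}{n!}\le(C_0L)^ne^{\beta\mathcal E/(2L)}. \tag{2.3}$$

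**Lemma 1.** *For $L$ large and $\varepsilon$ small there are functions $g_0=f_0,g_1,\dots,g_L$ such that*
$$|g_j-f(t_j)|\le C\varepsilon^\vartheta W\Gamma_\beta,\qquad |g_j|\le\min(A+1,CW)\,\Gamma_\beta,$$
$$g_{j+1}^{\otimes s}=\sum_{n\ge0}Q^\varnothing_{s,n}g_j^{\otimes(s+n)},\qquad \big\||Q^\varnothing|_{s,n}|g_j|^{\otimes(s+n)}\big\|_1\le C^s2^{-n}.$$

*Proof.* Let $\|\phi\|_j=\sup|\phi|/\Gamma_{2\beta-j\beta/L}$ and $\|\phi\|_{j,W}=\|\phi/W\|_j$. Take $s=1$, and let $\mathcal E$ be the total energy of the starting and created particles. By (2.3), the sum over parents of $\prod(1+|v_p|)$ is at most $n!(C_0L)^{n/2}e^{\beta\mathcal E/(4L)}$. The times have volume at most $(T/L)^n/n!$. Energy conservation and Gaussian integration give
$$\big\||Q^\varnothing|_{1,n}(|\phi_0|\otimes\dots\otimes|\phi_n|)\big\|_{j+1}\le(C_0/\sqrt L)^n\prod_k\|\phi_k\|_j. \tag{2.4}$$
Every final position $y$ satisfies $W(y)\le C(1+n)^{d+1}e^{\beta\mathcal E/(4L)}W(x_1)$. So (2.4) also holds, with an extra factor $C$, when the weighted norm is used on the left and on any one factor on the right.

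Take $L$ so large that $C_0(A+1)/\sqrt L\le1/4$. Define $\Phi^\varepsilon\phi=\sum_nQ^\varnothing_{1,n}\phi^{\otimes(1+n)}$. On the ball $\|\phi\|_j\le A+1$, this map is Lipschitz from $\|\cdot\|_{j,W}$ to $\|\cdot\|_{j+1,W}$, uniformly for $0\le\varepsilon\le1$.

Iterating Duhamel's formula for the tensor powers of $f$ gives $f(t_{j+1})=\Phi^0f(t_j)$. The remainder tends to zero by (A1) and the estimate proving (2.4). The map $\Phi^0$ fixes $0$ and commutes with translations. Hence both bounds in (A2) propagate to $f(t_j)$ in the norm $\|\cdot\|_{j,W}$, with a constant $C$.

The pseudo-trajectories for $\Phi^\varepsilon$ and $\Phi^0$ have equal velocities, and their positions differ by at most $Cn\varepsilon$. Therefore
$$\|\Phi^\varepsilon f(t_j)-f(t_{j+1})\|_{j+1,W}\le C\varepsilon^\vartheta\sum_n(1+n)^C4^{-n}.$$
Set $g_{j+1}=\Phi^\varepsilon g_j$. Induction gives $\|g_j-f(t_j)\|_{j,W}\le C\varepsilon^\vartheta$, and so $\|g_j\|_j\le A+1$. The statements for general $s$ follow by multiplying $s$ one-particle series and interleaving their creation times. ∎

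In particular $f(t)\le CW\Gamma_\beta$ throughout $[0,T]$. Mass is therefore conserved, and $\|g_L\|_1\le1+C\varepsilon^\vartheta$.

Define the *correlation errors* by $E_0=1$ and
$$E_h(t_j)=\sum_{I\subset[h]}(-1)^{h-|I|}F_I(t_j)\otimes g_j^{\otimes I^c},\quad\text{so that}\quad F_s(t_j)=\sum_{H\subset[s]}E_H(t_j)\otimes g_j^{\otimes H^c}. \tag{2.5}$$
A set used as a subscript indicates the variables. Condition (I) is a bound on $E_h(0)$.

## 3. One layer

Put $K_L=\lceil\ell^B\rceil$ and $K_j=K_{j+1}^{30}$. We shall prove, by induction on $j=0,\dots,L-1$, the estimate
$$\big\||Q|_{s,n}F_{s+n}(t_j)\big\|_1\le\Lambda^s2^{-n}\qquad(s\ge1,\ s+n\le K_j^7). \tag{$P_j$}$$
It concerns only finitely many terms of the BBGKY series. The next lemma shows that this suffices to truncate the series.

**Lemma 2.** *Assume $(P_j)$ and let $K=K_j$. For $1\le s\le K$,*
$$\Big\|F_s(t_{j+1})-\sum_{n\le K}Q_{s,n}F_{s+n}(t_j)\Big\|_1\le\Lambda^s2^{-K}.$$

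*Proof.* Fix a test function $|\varphi|\le1$, a realization of the gas, and an ordered $s$-tuple $J$ of its particles. For a set of particles $S\supset J$, consider the histories that start at time $u$ from the true states of $S$ and end at $t_{j+1}$ with exactly $J$ remaining. Let $X_S(u)$ be the sum over these histories of $\varphi(\text{final state})$, multiplied by the product of the signs. Put
$$X^J(u)=\sum_{|S|\le s+K}X_S(u).$$
By (2.1), we must bound
$$\mu^{-s}\,\mathbb E\sum_J\big(X^J(t_{j+1})-X^J(t_j)\big).$$
Let $\mathcal N_{s,n}$ count the triples $(J,S,\text{history})$ starting at $t_j$ with $n$ removals. Then (2.1) also gives $\mathbb E\mathcal N_{s,n}=\mu^s\||Q|_{s,n}F_{s+n}(t_j)\|_1$.

*Cancellation.* Each $X_S$ is constant between true collisions. Suppose $p$ and $q$ collide at time $u$, and write $\Delta X_S=X_S(u+)-X_S(u-)$. This jump vanishes if $S$ contains neither particle. If $S$ contains both, sort the histories from $u-$ according to whether a particle is removed at $u$. This gives
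$$\Delta X_S=-\mathbf 1_{q\notin J}\,\Delta X_{S\setminus q}-\mathbf 1_{p\notin J}\,\Delta X_{S\setminus p}.$$
Consequently $\Delta X^J$ is the sum of $\Delta X_S$ over the sets of size exactly $s+K$ that contain exactly one of $p,q$. Each term in that sum corresponds to a history of $S\cup\{p,q\}$ with $K+1$ removals, the first at time $u$.

*Extension to $t_j$.* The *backward cluster* of a particle at time $u$ consists of that particle and all those linked to it by a chain of true collisions with decreasing times in $[t_j,u]$.

Extend each of the above histories back to $t_j$ along the true motion, adjoining every new collision partner. Read forward, the adjoined particles are removed with sign $+$. The extended history starts from the union of $s+K+1$ backward clusters. The extension is injective, because $u$ is the time of the $(K+1)$-th removal counted from the end.

Let $\mathcal B$ be the event that some backward cluster in the layer has more than $K^5$ elements. Outside $\mathcal B$ we have shown that
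$$\sum_J|X^J(t_{j+1})-X^J(t_j)|\le\sum_{K<n\le K^7-s}\mathcal N_{s,n}.$$
By $(P_j)$, the right side has expectation at most $\mu^s\Lambda^s2^{-K}$.

*The event $\mathcal B$.* A cluster grows only by union with one other cluster. So the first cluster of size greater than $K^5$ has size at most $2K^5$. It defines a history with one survivor, which we continue freely to $t_{j+1}$. Hence
$$\mathbb P(\mathcal B)\le\sum_{K^5\le n<2K^5}\mathbb E\mathcal N_{1,n}\le\mu\Lambda2^{-K^5}.$$
In every realization, $\sum_J|X^J(t_{j+1})-X^J(t_j)|\le(1+N)^{2K}e^{CK^4}$. Since $K\ge\ell$, this bound has $L^2$ norm at most $e^{CK^4}$. By Cauchy–Schwarz, $\mathcal B$ contributes at most $e^{CK^4-cK^5}\le2^{-K}$. ∎

Two particles of a pseudo-trajectory have a *contact* whenever their distance is at most $\varepsilon\sigma$, whatever their status. We exclude a parent and its child at the instant of creation. The *family* of a starting particle consists of that particle and all its descendants.

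Given a set $H$ of final particles, call a starting particle *active* if some member of its family lies in $H$ or has a contact. Let $Q^{I,H}$ be $Q^I$ restricted to the pseudo-trajectories in which all particles of $H$ are real and all starting particles are active.

**Lemma 3.** *Assume $(P_j)$. For $1\le h\le K_j^{1/2}$,*
$$E_h(t_{j+1})=\sum_{n\le K_j}\sum_{I\subset[h]}\sum_{H\subset[h+n]}(-1)^{h-|I|}Q^{I,H}_{h,n}\big[E_H(t_j)\otimes g_j^{\otimes H^c}\big]+\mathrm{Rem},$$
*where $\|\mathrm{Rem}\|_1\le e^{-K_j/2}$. Each term is a linear operator in $E_H$ with $L^1$ norm at most $e^{C(h+K_j)^4}$.*

*Proof.* Insert Lemmas 1 and 2 into the definition of $E_h(t_{j+1})$, and discard the terms with more than $K_j$ creations in total. By $(P_j)$ and Lemma 1, the total error is at most $\Lambda^h2^{-K_j}\le e^{-K_j/2}$. Interleaving the real and ghost creation times produces $Q^I$. Expand the correlation function of the final real particles by (2.5). This gives the stated formula without the activity condition.

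If some starting particle is inactive, take the first one and switch its family between real and ghost. That family has no contact, so all trajectories, all contacts and validity are unchanged. Its particles carry factors $g_j$ in both cases. Only the sign changes. This involution cancels all such terms.

For the operator bound, apply (2.2) to the real particles and Lemma 1 to the ghosts. ∎

## 4. Proof of the theorem from a contact estimate

We estimate two quantities together:

* **(a)** the left side of $(P_j)$, assuming $(P_i)$ for $i<j$;
* **(b)** $\|E_s(t)\|_1$ for $1\le s\le K_L$, assuming all $(P_i)$. In this case put $j=L-1$.

In (a), expand $F_{s+n}(t_j)$ by (2.5), and then apply Lemma 3 in layers $j-1,\dots,0$. In (b), apply Lemma 3 in every layer.

### 4.1 Skeletons

The resulting terms are indexed by *skeletons* $(n_i,I_i,H_i)_{0\le i\le j}$. Put $h_i=|H_i|$ and $h_{j+1}=s$. Layer $i$ starts with $h_{i+1}$ particles, of which those in $I_i$ are real, and it has $n_i$ creations. At time $t_i$ the particles outside $H_i$ are dropped, each with a factor $g_i$. The particles of $H_0$ do not overlap and carry $E_{h_0}(0)$. If $H_i$ is empty, so are all lower layers.

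We have $h_{i+1}\le2K_{i+1}^7\le K_i^{1/2}$ whenever Lemma 3 is applied in layer $i$. A remainder from that layer is amplified by at most $\exp(CK_{i+1}^{28})$, so it contributes at most $e^{-K_i/4}$. In total, the remainders contribute at most $2^{-K_j^7}$ in (a), and at most $\varepsilon^{s+1}$ in (b).

Fix a skeleton. From now on write $n'=\sum n_i$ and $n=s+n'$, so that $n\le\Lambda$. The *nodes* are the $s$ initial particles, called *roots*, followed by the $n'$ creations in order. Families now mean families of roots, through all layers. The words "first", "before" and "after" refer to the backward construction unless stated otherwise.

### 4.2 A random pseudo-trajectory

Define a probability $\mathbf P$ by sampling the following independently.

For a root $a$, sample its state $\xi_a$ with density proportional to $W\Gamma_{\beta/4}$. For a creation $a$, the $\iota(a)$-th in layer $i$, sample:

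* an exponential waiting time of rate $n_iL/T$, measured from the previous creation in the layer, or from the top of the layer if there is none;
* a uniform parent among the $h_{i+1}+\iota(a)-1\ge\iota(a)$ particles present;
* a uniform type, gain or loss;
* $\xi_a=(\omega,v,\alpha)$, with $\omega$ uniform and $(v,\alpha)$ of density proportional to $\Gamma_{\beta/4}$.

Replace $\omega$ by $-\omega$ if necessary to obtain the sampled type. The process is stopped, and called invalid, if a waiting time overshoots its layer or real particles overlap.

Let $\widetilde{\mathbf P}$ be the variant in which each parent is chosen with probability proportional to $1+|v_p|$.

**Proposition 4.** *Fix $M\geq1$. For small $\varepsilon$, uniformly in the skeleton and in $k\ge0$:*

1. $\widetilde{\mathbf P}(\text{valid, and there is a contact})\le\Lambda\varepsilon$.
2. $\mathbf P(\text{valid, and at least }k\text{ families have a contact})\le(\Lambda\varepsilon^c)^k$.
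3. $\mathbf P(\text{valid, and at least }k\text{ particles have a contact})\le e^{n-Mk}$.

We prove this in Section 5, and first deduce the theorem.

Let $\mathcal G$ be the event that the process is valid and satisfies all restrictions imposed by Lemma 3. Let $\mathcal E$ be the sum of the sampled energies. It equals the sum of the energies of the last states, and it bounds the energy present at any time. Put
$$w=\mathbf 1_{\rm valid}\,e^{-\beta\mathcal E/4}\prod_{\text{creations}}(1+|v_{\rm parent}|),\qquad \eta_0=1,\qquad\eta_h=\varepsilon^{\max(1,c_0h)}\quad(h\ge1).$$
The $L^1$ norm of the term indexed by the skeleton is at most
$$\Lambda^sC^{h_0}\eta_{h_0}\prod_{i\le j}\Big[(C_0/L)^{n_i}e^{h_{i+1}}\Big]\;\mathbf E[w\mathbf 1_{\mathcal G}]. \tag{4.1}$$

To see this, note that Lebesgue measure on the times of layer $i$ is at most $(eT/(n_iL))^{n_i}$ times their law. The number of choices of parents is at most $(h_{i+1}+n_i)^{n_i}\le n_i^{n_i}e^{h_{i+1}}$.

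Bound the last states by Lemma 1 and (I), keeping a factor $W$ only for the root particles. This supplies $e^{-\beta\mathcal E}$, which we split into four equal factors. The first gives the sampling densities. The second absorbs $\prod(1+|v|)$ over the created particles. The third moves the $s$ factors $W$ to the starting positions, at cost $(Cs)^{Cs}\le\Lambda^s$. The fourth is in $w$. This proves (4.1).

Averaging over the parents from last to first, (2.3) gives $\mathbf Ew^2\le(C_0L)^{n'}$. Changing measure to $\widetilde{\mathbf P}$ replaces each factor $1+|v_{\rm parent}|$ by its average over the particles present, which (2.3) also bounds. Thus
$$\mathbf E[w\mathbf 1_{\mathcal G}]\le(C_0L)^{n'/2}\min\big\{\mathbf P(\mathcal G)^{1/2},\ \widetilde{\mathbf P}(\mathcal G)\big\}. \tag{4.2}$$

### 4.3 Summation

On $\mathcal G$, each particle of $H_i$ has a descendant below $t_i$, possibly itself, that has a contact or belongs to $H_0$. Distinct particles of $H_i$ have distinct such descendants. Therefore at least $h_*-h_0$ particles have a contact, where $h_*=\max_{i\le j}h_i$.

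At most $\prod4^{h_{i+1}}2^{n_i}$ skeletons have given numbers $(n_i,h_i)$. For small $\varepsilon$ we have $C^{h_0}\eta_{h_0}\le e^{-Mh_0/2}$. By (4.1), (4.2) and Proposition 4(3), these skeletons contribute at most
$$\Lambda^s\,e^{-Mh_*/2}\prod_{i\le j}(C_0/\sqrt L)^{n_i}(4e)^{h_i}. \tag{4.3}$$
Choose $L$ so that $C_0/\sqrt L\le1/2$, and then take $M\ge10L$. The sum of (4.3) over all $h_i$, and over $n_i$ for $i<j$, is at most $\Lambda^s2^{-n_j}$. This proves $(P_j)$ and closes the induction.

In case (b), at least $s-h_0$ families have a contact on $\mathcal G$. Fix $\kappa\in(0,1)$. If $h_0=0$, use Proposition 4(1), and otherwise use the definition of $\eta_{h_0}$. In both cases,
$$\eta_{h_0}\widetilde{\mathbf P}(\mathcal G)^{1-\kappa}\le\Lambda\varepsilon^{1-\kappa}\varepsilon^{\kappa c_0h_0}.$$
Parts (2) and (3) give
$$\mathbf P(\mathcal G)^{\kappa/2}\le\Lambda^s\varepsilon^{c\kappa(s-h_0)_+}\,e^{n/2}\,e^{-\kappa M(h_*-h_0)/4}.$$
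Bound the minimum in (4.2) by $\widetilde{\mathbf P}(\mathcal G)^{1-\kappa}\mathbf P(\mathcal G)^{\kappa/2}$. Use half of the exponent in $\varepsilon^{\kappa c_0h_0}$ to absorb $C^{h_0}e^{\kappa Mh_0/4}$. Summing as before, with $M=20L/\kappa$, we obtain
$$\|E_s(t)\|_1\le\varepsilon^{1-\kappa}(\Lambda\varepsilon^{c\kappa})^s\qquad(1\le s\le K_L).$$
Now (2.5), Lemma 1 and $\|g_L\|_1\le1+C\varepsilon^\vartheta$ give
$$\|F_s(t)-f(t)^{\otimes s}\|_1\le Cs\varepsilon^\vartheta+2\varepsilon^{1-\kappa}\sum_{h\ge1}(s\Lambda\varepsilon^{c\kappa})^h.$$
Taking $\kappa<1-\gamma$ proves the theorem, subject to Proposition 4 and (I).

## 5. Proof of Proposition 4

### 5.1 Preliminaries

Some sampled speed exceeds $n\ell$ with probability at most $Cne^{-cn^2\ell^2}\le\varepsilon^n$. This is negligible in all three assertions, so we condition on the complement. The conditioning preserves independence and at most doubles each density. All speeds, including those in the auxiliary processes below, are then at most a fixed power $R$ of $\ell$.

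Events always refer to a process before it is stopped. Put
$$\lambda=\varepsilon^{1/10},\qquad\delta=\lambda^4.$$

A root *issues* its own particle. A creation issues the child and, if it is a gain, also the parent. A *segment* is the part of a particle's trajectory from the moment it is issued until it is issued again or ends. It is *owned* by the issuing node. Each node owns at most two segments, and a segment is straight until its first contact.

The *predecessor* of a creation is the owner of the parent's segment just before that creation. This makes the nodes a forest. The forest and the time intervals of the segments depend only on the waiting times, parents and types. The *branch* of a node consists of the segments owned by it and by its descendants in this forest.

Given the parent's velocity $v_p$, each velocity issued by a creation has density at most $C(1+|\cdot-v_p|^{1-d})$. For a loss this is clear. For a gain there are three cases.

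* The parent's increment is a constant times $b\omega$. Given $\omega$, the scalar $b$ has bounded density. Polar coordinates give the bound.
* If the masses differ, the child's velocity is an invertible affine function of $v$ for each $\omega$, with constant determinant.
* If the masses are equal, the child's velocity minus $v_p$ is the projection of $v-v_p$ on $\omega^\perp$. It has bounded density on that hyperplane. Averaging over $\omega$ gives density at most $C|\cdot-v_p|^{-1}$.

Consequently an issued velocity $V$ satisfies, conditionally on the past and on the time, parent and type of its creation,
$$\mathbf P(V\in S)\le C|S|^{1/d},\qquad \mathbf P\big(\operatorname{dist}(V,\text{a given line})\le\rho\big)\le\Lambda\rho\quad(\rho\ge\varepsilon). \tag{5.1}$$
For the second bound, assume $\rho\le1$ and cut the cylinder into pieces of length $\rho$. They contribute at most $CR\rho^{d-1}+C\rho\sum_{k\le CR/\rho}k^{1-d}$.

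We also use that the $C\varepsilon$-neighbourhood of a curve of length at most $\Lambda$ has volume at most $\Lambda\varepsilon^{d-1}$.

### 5.2 First contacts

The *free process* uses the same sampled variables, but treats every particle as a ghost.

**Lemma 5.** *Under $\mathbf P$ or $\widetilde{\mathbf P}$, the free process has a contact with probability at most $\Lambda\varepsilon$. The probability that $k$ of its families each have an internal contact is at most $(\Lambda\varepsilon)^k$.*

*Proof.* Two segments owned by roots meet with probability at most $\Lambda\varepsilon^{d-1}$, by the randomness of one starting position. Two segments of the same node never meet.

In any other contact, the later of the two owners is a creation $a$, with parent $p$. The other segment belongs to a particle $q\ne p$ present just before $a$. At that moment, choose a dyadic $\rho\in[\varepsilon,CR]$ with
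$$\rho/2\le|v_p-v_q|+\varepsilon\le\rho.$$
Let $a'$ be the later of the owners of the segments of $p$ and $q$. Then $a'$ precedes $a$, and two events occur.

First, a velocity issued by $a'$ is within $\rho$ of a velocity issued earlier, or of the other velocity issued by $a'$. Given the earlier nodes, this has probability at most $\Lambda\rho$. We use (5.1), the bounded density of root velocities, and the fact that scattering preserves relative speed.

Second, a line issued by $a$ comes within $C\varepsilon$ of the line of some $q\ne p$ with $|v_p-v_q|+\varepsilon\ge\rho/2$. Put $y=x_p-x_q$ at the creation. If $|y|\ge C\varepsilon$, the issued velocity must lie within $CR\varepsilon/|y|$ of $v_q+\mathbb Ry$. The waiting time has density at most $\Lambda$, and $y$ is affine in time with speed $|v_p-v_q|$. By (5.1), the second event has conditional probability at most
$$\Lambda\sum_{p,q}\int_0^T\Big(\varepsilon+\frac{\varepsilon}{\varepsilon+|y(u)|}\Big)du\le\frac{\Lambda\varepsilon}{\rho}.$$
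The sum runs over all pairs with $|v_p-v_q|+\varepsilon\ge\rho/2$, so the rule for choosing the parent does not matter.

Multiply the two bounds and sum over the at most $\Lambda$ choices of $(a',a,\rho)$. For internal contacts in $k$ families, the $2k$ nodes involved are distinct. Successive conditioning then gives $(\Lambda\varepsilon)^k$. ∎

The process agrees with the free process until its first contact. This proves **Proposition 4(1)**. From now on we work under $\mathbf P$.

Call a node $a$ *exposed* if, at the first time its branch has a contact, it has one with a segment outside the branch. If $a$ is a creation, we also require that this contact involve a segment owned by $a$ and occur at least $\delta$ after $a$.

**Lemma 6.** *The probability that the process is valid and has $k$ exposed nodes with disjoint branches is at most $(\Lambda\lambda)^{k/2}$.*

*Proof.* Fix an ordered list $a_1,\dots,a_k$. Condition on all variables except $\xi_{a_1},\dots,\xi_{a_k}$, and suppose the branches are disjoint. Let $\Pi_r$ be the process run with the branches of $a_r,\dots,a_k$ deleted. It depends only on $\xi_{a_1},\dots,\xi_{a_{r-1}}$.

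If $a_r$ is a root, let $\mathcal A_r$ be the event that its freely evolved branch has a contact with a particle of $\Pi_r$. Changing the starting position translates this branch rigidly. So $\mathcal A_r$ has conditional probability at most $\Lambda\varepsilon^{d-1}$.

If $a_r$ is a creation, its parent's state just before the creation is determined by $\Pi_r$. Let $\mathcal A_r$ be the event that a straight line issued by $a_r$ comes within $C\varepsilon$ of a particle of $\Pi_r$ after a time at least $\delta$. Discretize that time with step $\varepsilon/R$. The issued velocity must lie in one of $\Lambda/\varepsilon$ balls of radius $C\varepsilon/\delta$, all determined by $\Pi_r$. By (5.1), the conditional probability is at most $\Lambda\varepsilon^{(d-1)/d}/\delta\le\Lambda\lambda$.

Hence at least half of the events $\mathcal A_r$ occur with probability at most $2^k(\Lambda\lambda)^{k/2}$.

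Now take $k$ exposed nodes with disjoint branches, and order them by the first contact times of their branches. Until the first contact of branch $r$, none of the branches deleted in $\Pi_r$ has had a contact. So $\Pi_r$ agrees with the rest of the process up to that time.

Thus $\mathcal A_r$ occurs unless the contact partner lies in a branch with a later index. In that case the two branches have the same first contact time. Break ties in one fixed order, and also in the opposite order. Each node satisfies its event in at least one of the two lists, so in one list at least half of the events occur. Summing over the at most $n^k$ lists finishes the proof. ∎

A family moves as in the free process until its first contact. So if it has a contact, either its root is exposed or it has an internal contact in the free process. Lemmas 5 and 6 prove **Proposition 4(2)**.

### 5.3 Crowded creations

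For part (3), we must show that few creations take place very close to a third particle, even when there have been many collisions before.

**Lemma 7.** *On a time interval within one layer and without creations, the sum of $|b|$ over all collisions is at most $\Lambda$. The set of times at which some pair satisfies $|x_p-x_q|\le\lambda^3$ and $|v_p-v_q|>\lambda$ has measure at most $\Lambda\lambda$.*

*Proof.* Let $\psi(y)=(\rho^2+|y|^2)^{1/2}$ and
$$\mathcal V=\sum_{p<q}m_pm_q\psi(x_p-x_q),$$
where ghosts are included in the sum. Then $|\mathcal V'|\le Cn^2R$. Between collisions,
$$\mathcal V''\ge\frac c\rho\sum_{p<q}|v_p-v_q|^2\mathbf 1_{|x_p-x_q|\le\rho}.$$
At a collision of $p$ and $q$, put $\nu=(x_p-x_q)/|x_p-x_q|$. In forward time, $\mathcal V'$ jumps by
$$\frac{2m_pm_q}{m_p+m_q}\,|b|\sum_lm_l\,\nu\cdot\big(\nabla\psi(x_p-x_l)-\nabla\psi(x_q-x_l)\big).$$
Every summand is nonnegative, by convexity of $\psi$. For $\rho=\varepsilon$, the summand $l=q$ is at least $c$. This gives the first assertion. Taking $\rho=\lambda^3$ gives the second. ∎

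Let $D_a$ be the number of particles, just before the creation $a$, whose velocity is within $\lambda$ of that of another particle present.

**Lemma 8.** $\mathbf P(D_a\ge k)\le\Lambda^n\lambda^{k/5}$.

*Proof.* Condition on the parents, types and species. Stop the process at the time $u$ of $a$, just before that creation. Suppose $m$ creations precede $a$, with factors $b_1,\dots,b_m$.

Let $Y=(y,V)$ list the last positions and velocities of the $s+m$ particles, taken at time $u$ or when they were dropped. The event $D_a\ge k$ forces $V$ into a set $S$ with
$$|S|\le\Lambda^n\lambda^{dk/2}.$$
Indeed, for either the increasing or the decreasing order of labels, at least $k/2$ velocities are within $\lambda$ of an earlier one.

The sampled variables have density at most $\Lambda^n\prod_{\rm roots}W(y_p)$, because each root particle travels a distance at most $RT$. By (2.1),
$$\mathbf E\Big[\mathbf 1_{D_a\ge k}\prod_ib_i^2\Big]\le\Lambda^n\mu^m\sup_u\int dY\,\mathbf 1_S(V)\prod_{\rm roots}W(y_p)\sum\prod_i|b_i|. \tag{5.2}$$
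The inner sum is over the valid pseudo-trajectories that end at $Y$, have the given parents and types, and have speeds at most $R$.

*Encoding the sum.* For $\zeta\in[0,\infty)^m$, define a deterministic forward evolution from $Y$. Insert each particle at its prescribed time, give it its prescribed status in each layer, and let real particles collide.

Each created particle $q$ has a counter, initially zero, which runs only in the layer of its creation. Whenever $q$ enters into contact with its parent, add the absolute value of their normal relative velocity to the counter. When the counter first exceeds $\zeta_q$, remove $q$, and scatter the parent or not according to the type.

A pseudo-trajectory in (5.2) is reproduced for all $\zeta$ in a box of volume $\prod|b_i|$. Distinct pseudo-trajectories have disjoint boxes. All these boxes lie in $[0,\Lambda]^m$. For real pairs this follows from Lemma 7, applied on at most $n+L$ intervals. A ghost pair enters into contact at most once on each such interval.

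Hence the inner sum in (5.2) is at most the measure of the set of $\zeta\in[0,\Lambda]^m$ for which the evolution performs all $m$ removals, with speeds at most $R$.

*Integrating the positions.* Fix $\zeta$ and $V$. Call a collision or a counted contact an *interaction*. A set of particles that has not yet interacted with its complement evolves autonomously, and this evolution commutes with translations.

List, in forward time, the interactions $(p_1,q_1),\dots,(p_l,q_l)$ that join different components of the interaction graph. Each created particle interacts with its parent. So every final component contains a root, and $l\ge m$. There are at most $\Lambda^n$ possible lists.

For a fixed list, use as coordinates the differences $y_{p_i}-y_{q_i}$ and one root position in each final component. This change of variables has Jacobian one.

Given the first $i-1$ differences, the two components joined at step $i$ have determined trajectories up to translation. For them to meet, the $i$-th difference must lie within $C\varepsilon$ of a curve of length at most $2RT$. Integrate the differences from last to first, and then integrate the remaining positions against $W$. The result is at most $\Lambda^n\varepsilon^{(d-1)m}$.

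Thus (5.2) is at most $\Lambda^n|S|$. Given the past and $\omega$, each $|b_i|$ has bounded density. Hence $\mathbf E\prod|b_i|^{-1/2}\le C^n$, with the product taken as zero if the process is stopped before $a$. Hölder's inequality with exponents $5$ and $5/4$ gives
$$\mathbf P(D_a\ge k)\le(\Lambda^n|S|)^{1/5}C^n\le\Lambda^n\lambda^{k/5}.\qquad∎$$

### 5.4 Proof of Proposition 4(3)

Call a node *marked* if it owns a segment with a contact. It suffices to show, for any fixed $\theta\in(0,1)$ and $M'$, and for small $\varepsilon$, that
$$\mathbf P(\text{valid, and at least }\theta n\text{ nodes are marked})\le e^{-M'n}. \tag{5.3}$$
Indeed, assertion (3) is trivial for $k\le n/M$ and for $k>n$. Otherwise at least $n/(2M)$ nodes are marked, and we take $M'=M$.

For any set $J$ of creations, the indices $\iota(a)$ are distinct within each layer. The multinomial theorem therefore gives
$$\prod_{a\in J}\frac1{\iota(a)}\le\frac{L^{|J|}}{|J|!}. \tag{5.4}$$

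A *tip* is a marked node with no marked strict descendant. Tips have disjoint branches. We split according to whether their number exceeds $\theta_1n$, for a small constant $\theta_1$.

**Few tips.** Suppose there are $m\le\theta_1n$ tips. The marked nodes and their ancestors form a set of $k\ge\theta n$ nodes, which can be partitioned into $m$ paths of the forest. There are at most $2^nm^k/m!$ choices of the set and the partition.

For each choice, $k-m$ creations have a prescribed predecessor. Given the earlier parents and types, a creation $a$ has a prescribed predecessor with probability at most $2/\iota(a)$. By (5.4), this case has probability at most
$$\sum_{k\ge\theta n}\ \sum_{m\le\theta_1n}\frac{2^n(2Lm)^k}{m!\,(k-m)!}\le n^22^n\Big(\frac{4eL\theta_1}{\theta}\Big)^{\theta n},$$
provided $4eL\theta_1\le\theta$. Here we used $m!(k-m)!\ge2^{-k}(k/e)^k$. Fix $\theta_1$ so small that this bound is at most $\frac12e^{-M'n}$ for all $n\ge1$.

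**Many tips.** Call a creation

* *hasty* if the waiting time of the next creation is at most $\delta$;
* *tight* if, just before it, some pair satisfies $|x_p-x_q|\le\lambda^3$ and $|v_p-v_q|>\lambda$;
* *slow* if its parent's velocity is within $\lambda$ of that of another particle present.

A tip with none of these properties is exposed. To see this, note that strict descendants of a tip have no contacts, and that two segments of one node move apart until one of them has a contact. So the first contact of the branch is between a segment of the tip and a segment outside the branch. This settles the case of a root.

If the tip is a creation that is neither tight nor slow, no other particle is within $\lambda^3$ of its parent. If it is not hasty, no particle is created during the next time $\delta$. Since $R\delta+\varepsilon\ll\lambda^3$, neither parent nor child has a contact during that time. So the tip is exposed.

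Put $k=\lceil\theta_1n/3\rceil$. If there are more than $\theta_1n$ tips, there are $k$ exposed tips, or $k$ hasty or tight creations, or $k$ slow creations.

The first alternative has probability at most $(\Lambda\lambda)^{k/2}$, by Lemma 6.

The second has the same bound. Waiting times are independent and have density at most $\Lambda$. Moreover, given the earlier nodes, a creation is tight with probability at most $\Lambda\lambda$, by Lemma 7.

For the third, let $\theta_2>0$ be small. The number $D_a$ is known before the parent of $a$ is chosen. If $D_a\le\theta_2n$, then $a$ is slow with conditional probability at most $\theta_2n/\iota(a)$. By Lemma 8 and (5.4), this alternative has probability at most
$$n\Lambda^n\lambda^{\theta_2n/5}+2^n\frac{(\theta_2nL)^k}{k!}\le n\big(\Lambda\lambda^{\theta_2/5}\big)^n+2^n\Big(\frac{3eL\theta_2}{\theta_1}\Big)^{\theta_1n/3}.$$

Choose $\theta_2$ small, and then $\varepsilon$ small. The three alternatives then have total probability at most $\frac12e^{-M'n}$, uniformly in $n$. This proves (5.3) and Proposition 4. ∎

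## 6. The initial laws satisfy (I)

Let $Z=(z_1,\dots,z_h)$ be non-overlapping, with $h\le\varepsilon^{-1/2}$. By packing, any $k$ of these particles contain $\lceil ck\rceil$ that are so far apart that no particle can overlap two of them.

**Grand canonical.** This computation is as in [11]. We have
$$F_h(0,Z)=f_0^{\otimes h}(Z)\,\mathbb P(\text{no particle of the gas overlaps any }z_i)\le f_0^{\otimes h}(Z).$$
Inclusion–exclusion gives
$$E_h(0,Z)=(-1)^hf_0^{\otimes h}(Z)\,\mathbb P(\text{every }z_i\text{ is overlapped}).$$
Well-separated $z_i$ must be overlapped by distinct particles. So the probability is at most $(C\mu\varepsilon^d)^{\lceil ch\rceil}=(C\varepsilon)^{\lceil ch\rceil}$. This proves (I).

For the lower bound stated in Section 1.3, let $X$ count the particles overlapping $z$. Then
$$\mathbb P(X\ge1)\ge\mathbb EX-\mathbb EX(X-1)\ge(1-C\varepsilon)\mu\int_{z'\text{ overlaps }z}f_0(z')\,dz'-C\varepsilon^2.$$
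Integrating against the continuous density $f_0$ gives $\|F_1(0)-f_0\|_1\ge c\varepsilon$.

**Canonical.** Put $\tilde f_0=(N_\alpha/\mu c_\alpha)f_0$. Since $|\tilde f_0-f_0|\le C\varepsilon f_0$, the binomial expansion shows that it suffices to prove (I) with $\tilde f_0$ in place of $f_0$.

Let $Y_1,\dots,Y_N$ be the independent particles before conditioning. Let $\mathcal Z(J)$ be the probability that the $Y_k$ with $k\notin J$ do not overlap. A fresh particle overlaps one of at most $N+h$ given particles with probability at most $C\varepsilon$. Hence
$$\mathcal Z(J)\le2^{|J|}\mathcal Z(\varnothing). \tag{6.1}$$

Independently for each $i$, choose $\pi(i)$ uniformly among the indices of the species of $z_i$. Let $\chi_I$ be the indicator that $\pi$ is injective on $I$ and that replacing $Y_{\pi(i)}$ by $z_i$, for all $i\in I$, gives a non-overlapping configuration. Then
$$F_I(0,Z_I)=\tilde f_0^{\otimes I}(Z_I)\,\mathbb E\chi_I/\mathcal Z(\varnothing).$$

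The sum $\sum_I(-1)^{|I|}\chi_I$ is bounded by $2^h$. It vanishes unless the particles outside $J=\pi([h])$ do not overlap. It also vanishes unless every $i$ has at least one of three defects:

1. $\pi(i)=\pi(i')$ for some $i'\ne i$;
2. $z_i$ overlaps some $Y_k$;
3. $Y_{\pi(i)}$ overlaps another $Y_k$ or some $z_{i'}$.

Indeed, if $i$ has no defect, then $\chi_{I\cup\{i\}}=\chi_I$ for all $I\not\ni i$.

One of the following cases must therefore hold. In each, we bound its probability jointly with non-overlap outside $J$, divided by $\mathcal Z(\varnothing)$, using (6.1).

* At least $h/3$ indices have defect 1. Then $k=\lceil h/6\rceil$ indices repeat an earlier value of $\pi$. The bound is $C^h(h\varepsilon)^k\le C^h\varepsilon^{(k+1)/2}$.
* At least $h/3$ indices have defect 2. Select $\lceil ch\rceil$ well-separated ones. Sum over the distinct particles overlapping them, and drop all other constraints on those particles. The bound is $C^h\varepsilon^{\lceil ch\rceil}$.
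* At least $h/3$ indices have defect 3 but not defect 1. Condition on $\pi$ and on the particles outside $J$. Reveal the remaining particles in increasing or decreasing order. In one of these orders, at least $\lceil h/6\rceil$ of them overlap a particle already known. The bound is $C^h\varepsilon^{\lceil h/6\rceil}$.

Each bound is at most $C^h\varepsilon^{\max(1,c_0h)}$ for a suitable $c_0\le1/2$. This proves (I) and completes the proof of the theorem. ∎
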